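# Undetectable Watermarks for Large Language Models Under Adversarial Edits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A watermark for a large language model (LLM) should leave the model's behavior unchanged and should survive editing. Existing undetectable watermarks that withstand a constant fraction of deliberately chosen insertions, deletions and substitutions need either unbounded entropy per token or the recently proposed permuted codes conjecture. We construct such a watermark from sparse learning parity with noise, with polynomially growing sparsity. One scheme serves every model, every vocabulary and every constant edit level $\delta$. It detects a passage of $m$ tokens after $\delta m$ edits whenever the passage's surprisal, truncated at $\log(1/\delta)$ per token, is at least $C\delta\log(1/\delta)\,m$. The editor may study many responses before choosing the edits, but does not hold the key. No scheme can achieve $C<1$. In particular, for models whose top next-token probability is at most $1-\Delta$, the optimal edit tolerance has order $\Delta$. We also obtain binary pseudorandom codes for a constant edit fraction that remain secure under adaptive decoding queries. The results are asymptotic, and the security level is superpolynomial but not subexponential.

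## 1 Introduction

Text written by LLMs is now hard to tell from text written by people. Watermarking addresses this problem by correlating the generated tokens with a secret key, so that a verifier who holds the key can test for the correlation [2, 3]. Since users revise generated text, and some do so in order to escape detection, the value of a watermark depends on how many edits it survives.

Li, Ruan, Wang, Long and Su [1] studied this question for the Gumbel-max watermark. They found the detection boundary for its pivotal statistics and an adaptive test that attains it. Their theory rests on two assumptions. First, the pseudorandom variables behave as fresh independent draws. Second, editing acts as a random mixture, in which each token keeps its signal with probability $\varepsilon_n$.

Against a deliberate editor, these assumptions conflict. If the pseudorandomness is a hash of the previous $h$ tokens, then changing one token in every $h+1$ leaves no window intact. If $h$ is kept bounded to limit this attack, contexts recur across responses and the pseudorandomness is reused. This leaves the underlying question: *how many freely chosen edits can a watermark survive if its outputs, taken together, must be indistinguishable from those of the model?*

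### 1.1 Our Contributions

We answer this question up to a constant factor, assuming the hardness of sparse learning parity with noise (LPN).

**An adaptively optimal watermark.** We construct an undetectable watermark, called ListLin, that survives a constant fraction of adversarial edits whenever the truncated entropy rate is a positive constant (Theorem 4.2). We impose no probabilistic model on the edits. The editor may choose prompts adaptively, edit a passage after reading it, and paste the result into other text. The detector knows neither the model, the entropy, nor the edit level.

**The order of the edit tolerance limit.** Our entropy condition is optimal up to its constant (Proposition 4.1). For the $\Delta$-regular models of [1], ListLin tolerates an edit fraction $c\Delta$, with $c$ independent of the vocabulary, and no scheme tolerates more than $\Delta$. For binary text of entropy rate $\alpha$, we tolerate a fraction $\Omega(\alpha/\log(1/\alpha))$. The bound in [8], which assumes a form of the permuted codes conjecture, is $\widetilde\Omega(\alpha^7)$.

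**Ideal binary pseudorandom codes for edits.** We obtain binary codes with pseudorandom codewords that tolerate a constant fraction of edits, even when the adversary can query both the encoder and the decoder (Theorem 4.4). To our knowledge, no such code was known from an LPN-type assumption.

The main obstacle is that an undetectable watermark needs a fresh nonce of superlogarithmic length. After a constant fraction of edits, that nonce has superpolynomially many plausible values. Our detector never enumerates them. We represent the nonce by a sparse vector, in such a way that a polynomial-size search finds a small set of coordinates containing its support. The text also carries noisy linear equations in this vector, and the detector solves them by Gaussian elimination. Without the key, these equations are sparse LPN samples in a much larger dimension.

### 1.2 Related Work

Christ, Gunn and Zamir [5] introduced undetectability. It is stronger than the single-response guarantee of the edit-robust scheme of Kuditipudi et al. [4]. Christ and Gunn [6] introduced pseudorandom codes (PRCs) and built them from LPN for substitutions and random deletions. Golowich and Moitra [7] handled adversarial edits, but their entropy per token grows logarithmically with the security parameter. Alrabiah et al. [12] constructed ideal PRCs for substitutions.

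Generic constructions over the binary alphabet reach only sublinear numbers of edits. Huang et al. [10] handle $O(n^{1-\varepsilon})$ edits, and Wang et al. [11] handle any $o(n)$ edits. The latter also rule out fully black-box constructions for a constant edit fraction from PRCs for substitutions or random edits. We therefore work directly with a hardness assumption.

The closest work is by Christ, Golowich, Gunn, Moitra and Wichs [8]. They obtain a constant edit fraction at constant entropy under the permuted codes conjecture, which they introduce and relate to permuted puzzles. Mazor, Morgan and Pass [9] extend this to large vocabularies in which a fraction $\alpha$ of tokens carry one bit of entropy, with tolerance about $\alpha^4$. Our result avoids that conjecture and has the optimal dependence on entropy. In two respects [8] is stronger: its editor may know the key, and its security is plausibly subexponential.

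Several components of our scheme are borrowed. Cutting text by accumulated surprisal comes from [5], and hashing the vocabulary from [7, 9]. Symbols that carry their own address come from [7], and enumerating edit balls around short blocks from [8]. Our embedding combines rejection sampling [17] with maximal coupling [18]. We also use min-wise hashing [19], secret scrambling of errors [20], information-set decoding [21], and linearization in the spirit of [22]. The new ingredient is the sparse representation of the nonce, which lets these tools operate at a constant edit rate.

### 1.3 Organization of the Paper

Section 2 fixes notation. Section 3 states the problem and describes ListLin. Section 4 gives the guarantees, and Section 5 discusses what remains open. The proofs are in the Supplementary Material.

## 2 Preliminaries

**Watermarking protocol.** A provider and a verifier share a key. The provider's generator takes the key, a prompt and a short *payload*, and uses the model to produce a response. The verifier's detector takes the key and a text, and returns a list of payloads. It *flags* the text if this list is nonempty. For detection alone, the payload can be fixed to zero.

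**Language models and entropy.** Logarithms are in base two, and $n$ is the security parameter. The vocabulary $\mathcal W$ and the response length $T\ge n$ are polynomially bounded in $n$. Shorter responses are padded with a deterministic token. Given the prompt and $w_1\cdots w_{t-1}$, a model computes in polynomial time a next-token prediction (NTP) distribution $\boldsymbol P_t=(P_{t,w})_{w\in\mathcal W}$ with rational entries. As in [1], let $\mathcal P_\Delta=\{\boldsymbol P:\max_wP_w\le1-\Delta\}$.

The surprisal of token $t$ is $S_t=\log(1/P_{t,w_t})$. A *passage* is an interval $I$ of a response, and its normalized truncated entropy is
$$
\mathrm{Ent}_\delta(I)=\sum_{t\in I}\min\Big\{1,\frac{S_t}{\log(1/\delta)}\Big\}.
$$
Some truncation is needed because one edit can remove a token of arbitrarily large surprisal.

**Edits.** An edit inserts, deletes or substitutes one symbol. We write $B(u,r)$ for the set of strings within $r$ edits of $u$.

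We treat sampling from rational probabilities as exact. Polynomially many random bits implement it with total error at most $2^{-n}$.

## 3 Method

### 3.1 Problem Formulation

Security is measured by an integer $k=k(n)$, defined in (1), which satisfies
$$
2^k\ge n^{2^{\Omega(\sqrt{\log\log n})}}.
$$
We call a circuit *feasible* if it has size $2^{O(k)}$, and a probability *negligible* if it is $2^{-\omega(k)}$. Guarantees in this sense imply the usual ones against polynomial-time adversaries.

An *adversary* is a feasible randomized circuit that adaptively submits prompts and payloads and reads the responses. All responses use the same key. We require three properties, for every model.

- **(U) Undetectability.** Every adversary has negligible advantage in distinguishing the generator from the model.
- **(S) Type I error control.** Every text of length $2^{O(k)}$ chosen independently of the key is flagged with negligible probability.
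- **(R$_{\delta,C}$) Robustness.** For every adversary, its final text $x$ has the following property except with negligible probability. If a substring of $x$ is within $\delta|I|$ edits of a passage $I$ of some response, where $|I|\ge n$ and $\mathrm{Ent}_\delta(I)\ge C\delta|I|$, then the detector's list on $x$ contains that response's payload.

### 3.2 The ListLin Watermark

**Parameters.** Let $d\ge4$ be the constant in Assumption 4.1 below. Put $\theta=1/(12d)$ and
$$
\begin{gathered}
b=\Big\lceil\frac{\log n}{\log\log n}\Big\rceil,\quad a=\lceil\sqrt{d\log b}\,\rceil,\quad k=\lceil b2^{\theta a/4}\rceil,\quad K=ka,\quad D=k2^{a^2},\\
\rho=\lceil2b/a\rceil,\quad L=2^{\lceil b/16\rceil},\quad N=Lb^3,\quad \Lambda=Lb^5,\quad g=\lceil b^{5/4}\rceil,\quad\tau=\lceil\sqrt b\,\rceil.
\end{gathered}\tag{1}
$$
Thus $k=b^{1+o(1)}$, $2^{a^2}=b^{d+o(1)}$ and $D=k^{d+1+o(1)}$.

A *level* is an integer $j$ with $4\le j\le J:=4+\lfloor\frac12\log\log\log n\rfloor$. It determines the alphabet $\Sigma=\{0,1\}^j$ and the quantities
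$$
\gamma=\frac{\theta^2a}{100j},\qquad r_1=\frac{12\gamma}\theta,\qquad r_2=4\gamma\rho,\qquad\ell_1=2^jr_1,\qquad\ell_2=2^jr_2 .
$$

**The key.** Divide the $T$ positions into *segments* of length $\Lambda$, the last possibly shorter. Each segment has an independent key with the following parts.

1. A uniform level $j$, a uniformly random function $H:\mathcal W\to\Sigma$, and a uniform start position $p$ in the segment.
2. Uniformly random functions $f_1,\dots,f_K:\Sigma^{\le\ell_1}\to\{0,1\}^a$, and a uniform bijection $\pi:[k]\times[a]\to[K]$.
3. A set of *marked* strings, containing each element of $\Sigma^{\le2\ell_2}$ independently with probability $1/L$.
4. A uniformly random function $G:\Sigma^{\le2\ell_2}\to\{0,1\}^b\times\mathbb F_2^{2b}$.
5. A uniform matrix $M_\sigma\in\mathbb F_2^{2b\times(D+g)}$ for each *address* $\sigma\in\{0,1\}^b$.

We apply $H$ to strings symbol by symbol.

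**The nonce.** A nonce is $z=(z_1,\dots,z_K)\in(\{0,1\}^a)^K$. Index the coordinates of $\mathbb F_2^D$ by pairs $(s,y)$ with $s\in[k]$ and $y\in(\{0,1\}^a)^a$. Let $\phi(z)\in\mathbb F_2^D$ have its ones exactly at
$$
\big(s,(z_{\pi(s,1)},\dots,z_{\pi(s,a)})\big),\qquad s\in[k].
$$

**Atoms and labels.** Let $q_t=\sum_{w:H(w)=H(w_t)}P_{t,w}$. Starting at $p$, cut the segment into *atoms*. An atom ends as soon as the product of its $q_t$'s is at most $2^{-2a}$. The first $K$ atoms form the *frame*. The next $N\rho$ atoms form $N$ consecutive *blocks* of $\rho$ atoms each. A *unit* is a frame atom or a block, and it is *complete* unless the segment ends before it does.

Each unit $u$ has a *core* and a *label*.

- If $u$ is the $i$th frame atom, is complete, and has $|u|\le\ell_1$, its core is $H(u)$. Its label is $f_i$ applied to the core.
- If $u$ is a complete block with $|u|\le\ell_2$, its core is the lexicographically first marked string in $B(H(u),r_2)$, provided there is one. Its label is $G$ applied to the core.
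- In all other cases, the core and label are $\bot$.

**Embedding a target.** Let $y$ be one of the $Q$ possible labels other than $\bot$. Here $Q=2^a$ for a frame atom and $Q=2^{3b}$ for a block. Draw $R=2^{4b}$ independent candidates for the next unit from the model, and let $R_{y'}$ count those with label $y'$. Give a candidate with label $y'\ne\bot$ the weight $\omega=\min\{1,R/(QR_{y'})\}$, and give every other candidate the weight $\omega=0$.

With probability $\min\{1,QR_y/R\}$, return a uniform candidate with label $y$. Otherwise, return a candidate chosen with probability proportional to $1-\omega$.

> **Algorithm 1: Generation of one segment, with payload $\mu\in\mathbb F_2^g$.**
>
> 1. Draw a uniform nonce $z$ and independent uniform addresses $\sigma_1,\dots,\sigma_N$.
> 2. If the addresses are distinct, set $v_i=M_{\sigma_i}(\phi(z),\mu)+e_i'+e_i''$. All coordinates of $e_i'$ and $e_i''$ are independent Bernoulli$(1/k)$. Otherwise, draw the $v_i$ uniformly.
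> 3. Sample the tokens before $p$ from the model.
> 4. Embed the targets $z_1,\dots,z_K$ in the frame, then the targets $(\sigma_i,v_i)$ in the blocks. Stop if the segment ends.
> 5. Sample the rest of the segment from the model.

A *window* of a string $x$ is a possibly empty substring together with its start position in $\{1,\dots,|x|+1\}$.

> **Algorithm 2: Detection on a text $x$.** Run these steps on $H(x)$ for every segment key.
>
> 1. **Lists.** Enumerate a start position, and from it lay out $B_0=\lceil b/a\rceil$ consecutive bins of width $\lceil(2^j\gamma K+1)/B_0\rceil$. Enumerate a nondecreasing map $\beta:[K]\to[B_0]$. Let $\mathcal L_i$ contain $f_i(u)$ for each $u\in\Sigma^{\le\ell_1}$ within $r_1$ edits of a window that starts in bin $\beta(i)$ and has length at most $\ell_1$.
> 2. **Supports.** Let $U_0$ contain each $(s,y)$ such that $y_l\notin\mathcal L_{\pi(s,l)}$ for at most $\theta a$ indices $l$. Enumerate all sets $U$ obtained by adding at most $b/\log D$ coordinates to $U_0$. Those with $|U|\le g$ are the *supports*.
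> 3. **Batches.** Order the marked windows of length at most $\ell_2$ by start position, and then by length. A *batch* is a run of at most $b^6$ consecutive entries.
> 4. **Linear algebra.** Enumerate a support $U$, a batch, and $\tau$ windows of that batch whose $G$-values $(\sigma,v)$ have distinct addresses. Solve the $\tau$ equations $M_\sigma(u,\mu)=v$ for $u\in\mathbb F_2^D$ supported on $U$ and $\mu\in\mathbb F_2^g$. If there is exactly one solution and it is nonzero, add its $\mu$ to the output list.

*Remark 3.1 (Two kinds of units).* The detector needs partial information about almost all of the nonce, and the short atoms supply this through lists. It needs exact information about only a few equations, and the long blocks supply this. A lightly edited block coincides with its own core with probability of order $1/L$, and then its label can be read without error.

## 4 Theoretical Guarantees

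Our only unproved hypothesis is the following.

**Assumption 4.1 (Sparse LPN).** There is an integer $d\ge4$ for which the following holds whenever $k^d\le D\le k^{d+2}$. Let $s\in\mathbb F_2^D$ be uniform, let the $u_i\in\mathbb F_2^D$ be uniform vectors of weight $k$, and let the $e_i$ be Bernoulli$(1/k)$, all independent. Then circuits of size $2^{O(k)}$ have advantage $2^{-\omega(k)}$ in distinguishing samples $(u_i,\langle u_i,s\rangle+e_i)$ from samples whose second entries are independent uniform bits.

Sparse LPN goes back to Feige [13] and Alekhnovich [14]. It is conjectured to be subexponentially hard with $D^{(1-\varepsilon)k/2}$ samples and sufficiently large inverse-polynomial noise [15]. We use only $D^{o(k)}$ samples, noise at least $D^{-1/d}$, and time $2^{O(D^{1/d})}$, where $d$ may be any large constant. However, most applications take $k$ constant or polylogarithmic, whereas our $k$ is a small power of $D$. The reduction in [16] does not derive this low-noise regime from dense LPN.

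*Remark 4.1 (Linear tests fail).* Suppose that $l\le k^{5/2}$ given rows $u_i$ sum to zero. Then at least half of their $lk$ nonzero positions repeat an earlier one, which has probability at most $2^{lk}(2k^{-1/2})^{lk/2}$. So, except with negligible probability, $2^{O(k)}$ rows contain no such dependency. In that case every nonempty parity of the labels has bias at most $(1-2/k)^{k^{5/2}}=2^{-\omega(k)}$.

### 4.1 Detectability

We begin with an elementary limit that applies to every scheme.

**Proposition 4.1.** *Let $0<\delta\le1/2$. If $C<1$, no scheme satisfies* (U), (S) *and* (R$_{\delta,C}$). *If $0<\Delta<\delta$, no scheme satisfying* (U) *and* (S) *tolerates an edit fraction $\delta$ for all models with NTP distributions in $\mathcal P_\Delta$.*

### 4.2 Adaptive Optimality

Our main theorem matches this limit up to a constant, at all edit levels at once.

**Theorem 4.2.** *ListLin runs in polynomial time and satisfies* (S). *Under Assumption 4.1, it also satisfies* (U), *and it satisfies* (R$_{\delta,C}$) *for every constant $\delta\in(0,1/2]$, with $C=10^6d^2$.*

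The next corollary restates the theorem under the entropy conditions used in [1], [9] and [8], respectively.

**Corollary 4.3.** *Under Assumption 4.1, there is $c=c(d)>0$ such that the following holds for all constants $\Delta,\alpha\in(0,1/2]$. For every adversary, except with negligible probability, ListLin detects a passage of length $m\ge n$ after $\delta m$ edits in each of these cases:*

1. *All NTP distributions of the model lie in $\mathcal P_\Delta$, and $\delta=c\Delta$.*
2. *At least $\alpha m$ tokens of the passage have $S_t\ge1$, and $\delta=c\alpha/\log(1/\alpha)$.*
3. *The vocabulary is binary, the passage has $\sum_tS_t\ge\alpha m$, and $\delta=c\alpha/\log(1/\alpha)$.*

### 4.3 Ideal Pseudorandom Codes

For the uniform binary model, the adversary may also be given access to the decoder. In analogy with [12], the *ideal encoder* returns a fresh uniform string in $\{0,1\}^n$ at each call. The *ideal decoder* accepts exactly the strings within $\delta n$ edits of an earlier output.

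**Theorem 4.4.** *Under Assumption 4.1, there are a constant $\delta>0$ and a stateless polynomial-time secret-key encoder and decoder such that every feasible circuit with adaptive access to both has negligible advantage in distinguishing them from the ideal pair.*

## 5 Discussion

Under sparse LPN, an undetectable watermark can tolerate an edit fraction of the optimal order without any probabilistic model of the editor. ListLin establishes feasibility only. Its constants are large, and its asymptotics take effect far beyond practical text lengths.

Several questions remain. Our editor does not know the key, and detector queries are covered only in the setting of Theorem 4.4. An editor who knows the marked strings can defeat ListLin, so that case needs a different decoder. It would also be valuable to reach subexponential security, to rely on dense or constant-sparsity LPN, and to find the best constant $C$.

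# Supplementary Material

## A Proofs of the Theoretical Guarantees

**Notation.** Throughout, $n$ is sufficiently large. Implied constants may depend on $d$ and on the fixed $\delta$. The adversary's *view* consists of its coins, its queries and the responses. Since $k=b^{1+o(1)}$, any probability $2^{-\Omega(b^{5/4})}$ is negligible. Union bounds over $2^{O(k)}$ events preserve negligibility.

### A.1 Proof of Proposition 4.1

Choose $\eta>0$ with $C\delta<\eta<\delta$. Let the model emit independent bits, each equal to $1$ with probability $\eta$. With probability tending to one, a response has between $C\delta T$ and $\delta T$ ones. By (U), so does a watermarked response.

Each $1$ contributes one to $\mathrm{Ent}_\delta$. Such a response therefore meets the entropy condition and lies within $\delta T$ edits of $0^T$. Robustness forces the detector to flag the fixed text $0^T$, contradicting (S). For the second claim, use the same model with $\eta=\Delta$. ∎

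### A.2 Auxiliary Lemmas

**Lemma A.1 (Edit balls).** *Let $|\Sigma|\ge2$, $0<\delta\le1$ and $|u|\le2r/\delta$. Then $|B(u,r)|\le(21|\Sigma|/\delta)^r$. In particular, at every level,*
$$
|B(u,r_1)|\le2^{\theta a/2}\ \text{ if }|u|\le\ell_1,\qquad |B(u,r_2)|\le L\ \text{ if }|u|\le2\ell_2 .
$$

*Proof.* Describe an edit script by $|u|+\lfloor r\rfloor\le3r/\delta$ steps, padding it with copy steps. At most $r$ steps are not copies, and each of those has $2|\Sigma|+1$ options. Their positions can be chosen in at most $(3/\delta)^r(1+\delta/3)^{3r/\delta}\le(3e/\delta)^r$ ways. This gives the first bound.

At level $j$, take $\delta=2^{-j}$, so that the bound is at most $2^{4jr}$. Finally, $4jr_1=0.48\,\theta a$ and $4jr_2=0.16\,\theta^2a\rho\le b/16$. ∎

**Lemma A.2 (Hashing).** *Fix a level $j$.*

1. *Fix a response, and put $X_t=\min\{1,S_t/j\}$ and $Y_t=\min\{1,\log(1/q_t)/j\}$. Then $\mathbb E_HY_t\ge X_t/2$.*
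2. *Fix $H$, a history ending at an atom boundary, and a string $u$ over $\Sigma$. Under the model, the probability that the next $i$ atoms are completed and together hash to $u$ is at most $2^{-2ai}$.*

*Proof.* (1) Put $\delta=2^{-j}\le1/16$ and $P=P_{t,w_t}$. We have $\mathbb E_H(1-q_t)=(1-\delta)(1-P)$ and $\max\{q_t,\delta\}\le q_t+\delta(1-q_t)$. Hence
$$
\mathbb E_H\max\{q_t,\delta\}\le P+2\delta(1-P)\le\sqrt{\max\{P,\delta\}}.
$$
By monotonicity, it suffices to check the last inequality for $P\ge\delta$. In that range, $\sqrt P-P\ge\sqrt\delta(1-P)/2\ge2\delta(1-P)$. Now apply Jensen's inequality to $-\log$.

(2) Every token string in the event has probability
$$
\prod_tq_t\cdot\prod_t\frac{P_{t,w_t}}{q_t}\le2^{-2ai}\prod_t\frac{P_{t,w_t}}{q_t}.
$$
Given the preceding tokens, the ratios $P_{t,w}/q_t$ sum to one over $w\in H^{-1}(u_t)$. So the last products sum to at most one over all strings that hash to $u$. ∎

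**Lemma A.3 (Embedding).** *Suppose that the target is fresh and uniform. Then, for every key, the returned unit has the model's distribution.*

*Suppose also that the label function ($f_i$ or $G$) is uniformly random, with the rest of the key fixed. Assume that a candidate has any given core other than $\bot$ with probability at most $\xi$, where $1/R\le\xi\le1/Q$. Then, conditional on any returned unit whose core is not $\bot$, its label differs from the target with probability at most $4\sqrt{Q\xi}$.*

*Proof.* Fix the key and the candidates, and average over the target. The first branch returns a candidate of weight $\omega$ with probability $\omega/R$. The second branch therefore returns it with probability $(1-\omega)/R$. So the returned index is uniform and independent of the candidates and the key. This proves the first claim. It also shows that, given the returned unit, the other candidates remain independent model samples.

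Let the returned unit have core $c\ne\bot$ and label $y$, and put $Z=QR_y/R$. Given the key, the candidates and the returned index, the second branch has probability $1-\omega\le(Z-1)_+$.

Write $Z=Z_0+Z_1$, where $Z_0$ is the contribution of the candidates with core $c$. Then $\mathbb EZ_0\le Q/R+Q\xi\le2Q\xi$. The term $Z_1$ is $Q/R$ times a sum of $R-1$ indicators, each of mean at most $1/Q$. Distinct cores receive independent labels, so any two of these indicators have covariance at most $\xi/Q$. Thus $\mathbb EZ_1\le1$ and $\operatorname{Var}Z_1\le Q/R+Q\xi\le2Q\xi$. It follows that
$$
\mathbb E(Z-1)_+\le2Q\xi+\sqrt{2Q\xi}\le4\sqrt{Q\xi}.\qquad∎
$$

By Lemmas A.1 and A.2, we may take $\xi=2^{-2a}$ for frame atoms and $\xi=L2^{-4b}$ for blocks. The respective failure probabilities are at most
$$
4\cdot2^{-a/2}\qquad\text{and}\qquad4\sqrt L\,2^{-b/2}.\tag{2}
$$

### A.3 Proof of Theorem 4.2

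#### A.3.1 Running Time and Type I Error

Since $2^J=O(\sqrt{\log\log n})$, the tables indexed by strings over $\Sigma$ have size $2^{O(b2^J)}=n^{o(1)}$. Also $R,\Lambda=n^{o(1)}$, so key generation and text generation take polynomial time.

Since $\log(K/B_0)=O(a)$, there are at most $\binom{K+B_0}{B_0}=2^{O(b)}$ maps $\beta$. There are at most $(D+1)^{b/\log D}=2^{O(b)}$ ways to enlarge $U_0$. A batch has at most $b^{6\tau}=2^{o(b)}$ subsets of size $\tau$. The detector thus solves at most $T(|x|+1)^2n^{o(1)}$ linear systems, and it runs in polynomial time.

Now fix $x$ and everything in the key except the matrices. This fixes the supports and the pairs $(\sigma,v)$ that the detector examines. A given nonzero vector satisfies a given system with probability $2^{-2b\tau}$, because the addresses are distinct. Each system has at most $2^{2g}$ candidate vectors. The Type I error is therefore at most $(|x|+1)^22^{-b^{3/2}}$, which proves (S).

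#### A.3.2 The Ideal Experiment and Undetectability

In the *ideal experiment*, Step 2 of Algorithm 1 always draws the $v_i$ uniformly. The vectors $e_i''$ are still drawn but are not used. All targets are now independent and uniform, so Lemma A.3 gives the following facts.

- **(I1)** For every key, each response has the model's distribution given the past. Hence the view is independent of the key.
- **(I2)** Fix a response. Conditional on the view, the data of its segments (segment key, targets and candidates) are independent across segments. The bounds (2) remain valid under this conditioning.

To see (I2), factor the law of each embedding step into two terms. The first is the model's probability of the returned unit. The second is the conditional law of the target and candidates, given that unit, its history and the segment key. The first terms, together with the directly sampled tokens, form the law of the responses. Each second term involves only one segment key.

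The *transcript* consists of the view, the key without its matrices, all targets, and all vectors $e_i''$.

**Lemma A.4 (Transfer).** *Under Assumption 4.1, every feasible circuit has negligible advantage in distinguishing real from ideal transcripts.*

*Proof.* Write $M_\sigma=[M_\sigma^1\mid M_\sigma^2]$, where $M^1_\sigma$ has $D$ columns. For each response and segment, draw in advance the nonce $z$. Also draw, for every address $\sigma$, the pad $M_\sigma^1\phi(z)+e'$ with fresh noise. The generator obtains $v_i$ by adding $M_{\sigma_i}^2\mu+e_i''$ to the pad for $\sigma_i$. It uses each pad at most once, so replacing all pads by independent uniform vectors gives the ideal transcript.

Make this replacement one matrix row at a time. There are polynomially many rows. Across responses, the pad bits belonging to a row $s$ are $\langle\phi(z),s\rangle+e$. The vectors $\phi(z)$ are independent and uniform among *regular* vectors, meaning those with exactly one $1$ in each of the $k$ groups of coordinates.

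A uniform vector of weight $k$ is regular with probability $(D/k)^k/\binom Dk\ge k!/k^k\ge e^{-k}$. Hence $k^2\lceil e^k\rceil$ sparse LPN samples contain a regular one, except with probability $e^{-k^2}$. The reduction takes the first regular sample from a separate group of this size for each response. It recovers $z$ from that sample using $\pi$, and simulates everything else itself. It is feasible, so each hybrid step has negligible advantage. ∎

Lemma A.4 and (I1) prove (U).

#### A.3.3 A Certificate Survives the Edits

Round $\delta$ up to a power of two, $\delta=2^{-j}$. This cannot decrease $\mathrm{Ent}_\delta$. Fix one response, and call it *copied* if a substring of $x$ is within $\delta m$ edits of one of its passages $I$, where
$$
m=|I|\ge n,\qquad\mathrm{Ent}_\delta(I)\ge C\delta m/2.\tag{3}
$$
It suffices to show that, except with negligible probability, the payload is listed whenever the response is copied. Since $\mathrm{Ent}_\delta(I)\le m$, we may assume $j\ge4$. For large $n$ we also have $j\le\min\{J,2a\}$.

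Call a segment of this response *certified* if the following hold for its key.

- **(C1)** Its $N$ addresses are distinct.
- **(C2)** Some support formed by the detector on $x$ contains the support of $\phi(z)$.
- **(C3)** Some batch contains windows whose $G$-values are the targets $(\sigma_i,v_i)$ for $b^2$ different indices $i$.

**Lemma A.5.** *In the ideal experiment, the probability that the response is copied but has no certified segment is negligible.*

*Proof.* **Step 1: Degenerate segments are rare.** Call a segment *degenerate* if two of its addresses coincide. Also call it degenerate if it has two complete blocks $u,u'$, each of length at most $\ell_2$, such that $B(H(u),r_2)$ and $B(H(u'),r_2)$ intersect.

By Lemma A.1, each earlier block conflicts with at most $L^2$ hashed strings. By (I1) and Lemma A.2, given the key and the past, a segment is degenerate with probability at most
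$$
N^22^{-b}+N^2L^22^{-4b}\le2^{-b/2}.
$$
Consider a fixed interval of $m\ge n$ positions, and let $l=\lceil2^{-b/4}m/\Lambda\rceil\ge\sqrt n$. The probability that $l$ of the full-length segments inside it are degenerate is at most $\binom{\lfloor m/\Lambda\rfloor}{l}2^{-bl/2}\le2^{-l}$. So, except with negligible probability,
$$
\text{every passage of length }m\ge n\text{ contains at most }2^{-b/4}m/\Lambda\text{ degenerate full-length segments.}\tag{4}
$$

**Step 2: Many segments have surplus entropy.** Condition on a view in which the response is copied. As a function of the view, choose a passage satisfying (3) and an edit script. The script splits the corresponding substring of $x$ into consecutive, possibly empty *images* of the tokens of $I$.

Give token $t$ the *cost* $c_t$, equal to $\delta$ plus the number of edits that turn it into its image. Then $\sum_{t\in I}c_t\le2\delta m$. A run of tokens of total cost at most $r$ is within $r$ edits of its image, and both have length at most $r/\delta$.

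Put $A=400/\theta^2$. By (3) and the choice of $C$,
$$
\sum_{t\in I}(X_t/2-Ac_t)\ge(C/4-2A)\delta m\ge4\delta m.
$$
Call a full-length segment inside $I$ *good* if it contributes at least $2\delta\Lambda$ to this sum. The full-length segments that are not good contribute at most $2\delta m$ in total. The two ends of $I$ contribute at most $\Lambda\le\delta m$. Each good segment contributes at most $\Lambda/2$. Hence there are at least $2\delta m/\Lambda$ good segments.

**Step 3: A favorable start.** Fix a good segment. By (I1), its key still has its original distribution, so its level is $j$ with probability at least $1/J$. In that case, consider the sum $\sum_t(Y_t-Ac_t)$ over the segment. It is at most $\Lambda$, and by Lemma A.2 its mean over $H$ is at least $2\delta\Lambda$. It is therefore at least $\delta\Lambda$ with probability at least $\delta$.

For such an $H$, let $p^*$ be the position just after a prefix that minimizes the partial sum, allowing the empty prefix. Then
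$$
A\sum_{t=p^*}^{t'}c_t\le\sum_{t=p^*}^{t'}Y_t\quad\text{for every }t'\ge p^*\text{ in the segment},\qquad\sum_{t\ge p^*}Y_t\ge\delta\Lambda,\tag{5}
$$
where the last sum runs to the end of the segment. The start position equals $p^*$ with probability $1/\Lambda$. Condition on these choices of level, hash and start, which determine the atoms.

Each atom, including a final incomplete one, has $\sum_tY_t\le(2a+j)/j\le4a/j=A\gamma$. By (5), at least $\delta\Lambda j/(4a)-1$ atoms are complete. This exceeds $K+N\rho$, since $a(K+N\rho)=O(Lb^4)$ and $\Lambda=Lb^5$. Also by (5), the first $i$ atoms have total cost at most $\gamma i$. So the frame costs at most $\gamma K$, and the blocks together cost at most $2\gamma N\rho$.

If the balls of two blocks of length at most $\ell_2$ intersect, the segment is degenerate. Suppose they do not. We show that (C2) and (C3) then hold with probability $1-o(1)$, uniformly in the view.

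**Step 4: The support of the nonce.** The image of the frame has length at most $2^j\gamma K$. The detector therefore tries the correct start position, together with the map $\beta$ that records the bin in which each atom's image starts. Fix this choice.

The bins have width $O(a^32^{\theta a/4})$, and $\ell_1=O(a)$. Lemma A.1 gives
$$
|\mathcal L_i|\le O(a^4)\,2^{\theta a/4}\,2^{\theta a/2}\le2^{\theta a}.
$$
To specify an element of $U_0$, choose $s$, the exceptional indices, their values, and the remaining values. Thus
$$
|U_0|\le k\cdot2^a\cdot(2^a)^{\theta a}\cdot(2^{\theta a})^a=b^{7/6+o(1)}.
$$
Every permitted enlargement of $U_0$ consequently has size at most $g$.

Call frame atom $i$ *lost* if its cost exceeds $r_1$ or its label differs from $z_i$. If it is not lost, then $z_i\in\mathcal L_i$, because applying $H$ does not increase edit distance. At most $\gamma K/r_1=\theta K/12$ atoms cost more than $r_1$. By (2) and Markov's inequality, with probability $1-o(1)$ at most $\theta K/12$ of the others have the wrong label. In that case, a fraction at most $\theta/6$ of the atoms is lost.

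The ideal generator never uses $\pi$, so $\pi$ is independent of the lost set. Put $l=\lfloor\theta a\rfloor+1$. A given tuple $\pi(s,\cdot)$ contains at least $l$ lost atoms with probability at most
$$
\binom al(\theta/6)^l\le(e/6)^l\le2^{-\theta a}.
$$
The expected number of such tuples is at most $k2^{-\theta a}=o(b/\log D)$, because $\log D=O(a^2)$. Every other tuple has its coordinate of $\phi(z)$ in $U_0$. By Markov's inequality, with probability $1-o(1)$ some permitted enlargement contains the whole support of $\phi(z)$. This is (C2).

**Step 5: The equations.** At least $N/2$ blocks cost at most $4\gamma\rho=r_2$. Let $u$ be such a block and let $\tilde u$ be its image. Both have length at most $\ell_2$, and $H(\tilde u)\in B(H(u),r_2)$. Call $u$ a *hit* if $H(\tilde u)$ is marked and no other string in this ball is marked.

The balls are disjoint and have size at most $L$. So the hits are independent, and each has probability at least $L^{-1}(1-1/L)^{L-1}\ge1/(eL)$. Their expected number is at least $b^3/(2e)$. With probability $1-o(1)$, there are at least $b^2$ hits.

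Condition on the marks and take the first $b^2$ hits. The core of a hit $u$ is $H(\tilde u)$. By (2) and a union bound, with probability $1-o(1)$ the label of each of these hits equals its target. Each target is then the $G$-value of a marked window of $H(x)$.

It remains to place these windows in one batch. The images of the $N$ blocks have total length $O(Nb)$. So $O(Nb^2)$ windows of length at most $\ell_2$ start in that range, including its endpoint. The expected number of these that are marked is $O(Nb^2/L)=O(b^5)$. With probability $1-o(1)$ there are at most $b^6$ of them, and then they form a batch. This is (C3).

**Step 6: Amplification.** Given the view, each good segment is certified or degenerate with probability at least $\delta/(2J\Lambda)\ge2^{-b/8}$. These events are independent by (I2). By Step 2 and the Chernoff bound, at least $\delta2^{-b/8}m/\Lambda$ of them occur, except with probability $\exp(-n^{1-o(1)})$. This count exceeds the bound in (4). Removing the conditioning, a copied response has a certified segment except with negligible probability. ∎

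#### A.3.4 Return to the Real Experiment

A feasible circuit can decide from the transcript whether the response is copied and which segments are certified. Indeed, Steps 1–3 of Algorithm 2 do not use the matrices. By Lemma A.4, the conclusion of Lemma A.5 therefore holds in the real experiment as well.

We must still rule out that the surviving equations are mostly the noisy ones. Whenever a certified segment exists, select one, together with $b^2$ indices as in (C3). Use a fixed efficient rule that does not look at the noise. Let $E'$ be the event that a selection is made and at least a third of its indices have $e_i'\ne0$. Define $E''$ in the same way from the $e_i''$.

The event $E''$ can be decided from the transcript. In the ideal experiment, the $e_i''$ are independent of the selection, so $E''$ has probability at most
$$
2^{b^2}(2b/k)^{b^2/3}\le2^{-b^2}.
$$
By Lemma A.4, $E''$ is also negligible in the real experiment. There the responses and targets depend on the noise only through the sums $e_i'+e_i''$. Exchanging the two noise families shows that $\mathbb P(E')=\mathbb P(E'')$.

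Outside $E'\cup E''$, at least $b^2/3\ge\tau$ of the selected equations are noiseless. The detector examines $\tau$ of them together with the support from (C2). The nonzero vector $(\phi(z),\mu)$ solves this system.

Finally, a second solution would give a nonzero vector of weight at most $2g$ that is annihilated by $\tau$ matrices with distinct addresses in one segment key. The probability that any such vector exists is at most
$$
T(D+g+1)^{2g}\,2^{b\tau}\,2^{-2b\tau}=2^{-\Omega(b^{3/2})}.
$$
So the solution is unique and $\mu$ is listed, except with negligible probability. A union bound over the responses proves (R$_{\delta,C}$). ∎

### A.4 Proof of Corollary 4.3

Round $\delta$ up to a power of two, which at most doubles it. The inequalities below can then be tested efficiently from a response. By (U), it suffices to verify the entropy condition under the model.

(1) Let $\Delta'=\min\{1-\max_wP_{t,w},1/2\}\in[\Delta,1/2]$. Given the past, $S_t\ge\log(1/\Delta')$ with probability at least $\Delta'$. By concavity, $\Delta'\log(1/\Delta')\ge\frac12\Delta\log(1/\Delta)$. For small $c$ we have $\delta\le\Delta$ and $\log(1/\delta)\le(1+\log(1/c))\log(1/\Delta)$. Each term of $\mathrm{Ent}_\delta$ therefore has conditional mean at least
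$$
\frac{\Delta}{2(1+\log(1/c))}\ge2C\delta,
$$
provided $c$ is small enough. Azuma's inequality and a union bound give $\mathrm{Ent}_\delta(I)\ge C\delta|I|$ for all passages with $|I|\ge n$, except with probability $e^{-\Omega(n)}$.

(2) We have $\mathrm{Ent}_\delta(I)\ge\alpha m/\log(1/\delta)$. For small $c$,
$$
\delta\log(1/\delta)\le2c(2+\log(1/c))\alpha\le\alpha/(2C),\tag{6}
$$
which gives the entropy condition.

(3) Put $Z_t=(S_t-\log(1/\delta))_+$. Given the past,
$$
\mathbb E\,2^{Z_t/2}\le1+\sum_{w:P_{t,w}<\delta}\sqrt{\delta P_{t,w}}\le1+2\delta.
$$
By Markov's inequality, $\sum_{t\in I}Z_t\le8\delta m$ except with probability $2^{-\delta m}$. Take a union bound over passages. For small $c$, we obtain $\mathrm{Ent}_\delta(I)\ge\alpha m/(2\log(1/\delta))$, which is at least $C\delta m$ by (6). ∎

### A.5 Proof of Theorem 4.4

We use a re-encoding check, as in [12]. Apply ListLin to the uniform binary model with $T=n$. Choose a rational constant $\delta$ small enough that $C\delta\log(1/\delta)\le1$ and $\delta\log(42/\delta)\le1/2$. Every full response then satisfies the entropy condition.

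Assumption 4.1, with sparsity $n$, dimension $n^d$ and $n^{2d}$ samples, gives two efficiently samplable distributions that are statistically far apart and subexponentially indistinguishable. By [23, 24], such a pair yields a subexponentially secure pseudorandom function $F$. In particular, $F$ is secure against feasible circuits. Add its key to the key of ListLin.

For $\mu\in\mathbb F_2^g$, let $c(\mu)$ be the response generated with payload $\mu$ and coins $F(\mu)$. The encoder returns $c(\mu)$ for a uniform $\mu$. The decoder accepts $x$ if the detector lists some $\mu$ for which $c(\mu)$ is within $\delta n$ edits of $x$.

First replace $F$ by a random function. Compare the result with a hybrid in which every encoding uses fresh coins and decoding follows the ideal rule. The two can be coupled to agree until one of the following events occurs. We bound each event in the hybrid.

1. *The encoder draws a payload that was drawn earlier or was listed on an earlier query.* This has probability $2^{O(k)-g}$, which is negligible.

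2. *A query is within $\delta n$ edits of an earlier codeword, but that codeword's payload is not listed.* An adversary can draw the payloads and simulate the ideal decoder without the key. Theorem 4.2 and a union bound over queries show that this event is negligible.

3. *A listed payload $\mu$ that the encoder has not drawn has $c(\mu)$ within $\delta n$ edits of the query.* The coins of $c(\mu)$ are independent of the query and the ListLin key. An embedding step returns one of $R$ model samples, so it multiplies the probability of any continuation by at most $R$. There are at most $\lceil n/\Lambda\rceil(K+N)$ such steps. Hence $c(\mu)$ equals any given string with probability at most $2^{-n+O(n/b)}$. By Lemma A.1, at most $2^{n/2}$ strings of length $n$ are within $\delta n$ edits of the query. A union bound over queries and listed payloads shows that this event is negligible.

In the hybrid, decoding no longer uses the key. By (U), we may therefore replace the codewords by independent uniform strings. This gives the ideal pair. ∎
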